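\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\numberwithin{equation}{section}

\begin{document}

\title[Limits on the components]{Limits of Calabi-Yau metrics when a hypersurface breaks into components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ricci-flat K\"ahler metrics on $n$-dimensional anticanonical hypersurfaces that degenerate to a union of at most $n$ proportional divisors. We prove that on each component the rescaled metrics subconverge smoothly to a complete Calabi-Yau metric, with estimates at all intermediate scales. For two or three components the whole family converges. The limit is determined by a blow-up of an optimal transport potential.
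\end{abstract}

\maketitle

\section{Introduction}
Yau's theorem \cite{yau} provides a Ricci-flat metric in every K\"ahler class of a compact Calabi-Yau manifold, but it says little about the shape of that metric. One way to learn more is to let the manifold degenerate. When it breaks into several components the metrics collapse, and at the scale of the diameter each component should shrink to a vertex of a real polyhedron. The expectation is that a closer look at such a vertex reveals a complete Calabi-Yau manifold, of the kind first constructed by Tian and Yau \cite{ty}. We will confirm this for the degenerations known as intermediate complex structure limits.

The setting is the following. Let $M$ be a Fano manifold of dimension $n+1$ with $-K_M=d_*L$, where $L$ is ample and $d_*=d_0+\dots+d_k$ is a sum of positive integers, with
$$1\leq k\leq n-1.$$
Let $F_i\in H^0(M,d_iL)$ and $F\in H^0(M,d_*L)$ define smooth divisors which together have simple normal crossings, and put $D_i=\{F_i=0\}$. For small $t\neq0$,
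$$X_t=\{F_0F_1\cdots F_k=tF\}$$
is a Calabi-Yau $n$-fold. Let $\omega_t\in c_1(L)$ be its Ricci-flat metric and let $T=-\log|t|^2$. As $t\to0$ a part of $X_t$ converges to the affine manifold
$$U=D_0\setminus(D_1\cup\dots\cup D_k).$$

\noindent{\bf Question 1:} \emph{Do the metrics $\omega_t$, suitably rescaled, converge to a complete Ricci-flat metric on $U$?}\\

For $k=1$ this was answered by gluing, by Hein-Sun-Viaclovsky-Zhang \cite{hsvz} for $K3$ surfaces and by Sun-Zhang \cite{sz} for hypersurfaces in projective space. The limit is the Tian-Yau metric. For $k=2$ Collins and Li constructed a complete metric on $U$, modelled on a generalized Calabi ansatz, and proposed it as the limit \cite[\S2.8.1]{cl}. For general $k$, Y. Li \cite{li2} showed that the potentials of $\omega_t$, divided by $T$, converge to the solution $u$ of an optimal transport problem on a simplex, and Li-Tosatti \cite{lt2} treated the metrics over its generic part. Collins-Tong-Yau \cite{cty} constructed the generalized Calabi ansatz for all $k$ and pointed out its expected relation with the boundary behaviour of $u$. We know of no earlier answer to Question 1 for any $k\geq2$. The difficulty is that \cite{li2} determines the potential up to $o(T)$, while the metric on $U$ is carried by a term of size $T^{-k/n}$.

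The intersection $Z=D_0\cap\dots\cap D_k$ is a connected Calabi-Yau manifold of dimension $m=n-k\geq1$. Fix a metric on $L$ whose curvature $\theta$ is K\"ahler and restricts to a Ricci-flat metric on $Z$ (see \cite{cgz} for the extension from $Z$). Put
$$x_i=-\frac{\log|F_i|^2}{d_i},\quad x_F=-\frac{\log|F|^2}{d_*},\quad x=(x_1,\dots,x_k),\quad \rho=\sum_{j=1}^kd_jx_j.$$
We scale the metric so that $x_i,x_F\geq1$. With $dd^c=\frac{\sqrt{-1}}{2\pi}\de\bar\de$ we have $dd^cx_i=\theta$ off $D_i$. Let $\Omega_R=\{\rho<R\}\subset U$, and let $\mu$ be the Calabi-Yau volume form of $U$, normalized as in section \ref{prelim}. Finally let
$$\alpha=1+\frac kn,\qquad u_T(y)=T^\alpha u_1(y/T),$$
where $u_1$ is $u$ minus its tangent plane at the vertex corresponding to $D_0$ (see section \ref{convex}).

\begin{thm}\label{main}
Fix $z_*\in U$ and $\beta$ with $k/n<\beta<\alpha/2$. There are constants $c,C>0$ and, for small $t\neq0$, holomorphic embeddings $\iota_t:\Omega_{cT}\to X_t$ converging to the inclusion, numbers $a_t=(1+o(1))T^{k/n}$, and functions $\varphi_t$ with $dd^c\varphi_t=a_t\iota_t^*\omega_t$, such that the following hold.
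\begin{enumerate}
\item[(a)] We have $|\varphi_t-u_T(x)|\leq C\rho^\beta$ on $\Omega_{cT}$. For $1\leq r\leq T^{\alpha/2}$, the ball of radius $r$ about $\iota_t(z_*)$ in $(X_t,a_t\omega_t)$ has volume between $cr^{2nk/(n+k)}$ and $Cr^{2nk/(n+k)}$.
\item[(b)] Every sequence $t\to0$ has a subsequence along which $u_T$ converges to a function $\Phi$, homogeneous of degree $\alpha$. Along any such subsequence $T^{k/n}\iota_t^*\omega_t$ converges in $C^\infty$ on compact sets to a complete Ricci-flat K\"ahler metric $dd^c\varphi$ on $U$. Up to a constant, $\varphi$ is the only smooth plurisubharmonic function with
$$(dd^c\varphi)^n=\mu,\qquad \varphi=\Phi(x)+O(\rho^\beta).$$
\item[(c)] If $k\leq2$ there is only one possible $\Phi$, and the whole family converges.
\end{enumerate}
\end{thm}

The same statements hold on every other component. For $k=1$ the function $\Phi$ is the Calabi ansatz, and for $k=2$ it is the ansatz of Collins-Li. We do not use the constructions of \cite{ty,cl}; part (b) identifies our limit with any solution whose potential is within $O(\rho^\beta)$ of the ansatz. For $k\geq3$ we do not know whether the subsequence is needed.

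The method comes from Tosatti's work \cite{to} on degenerations of the K\"ahler class. There a cohomological bound is turned into a bound on lengths, by a lemma of \cite{dps}, and then into a diameter bound. This controls the Poincar\'e and Sobolev constants of the \emph{unknown} Ricci-flat metric, and the potential is estimated by an iteration with respect to that metric. We apply the cohomological bound to algebraic curves. This gives a trace inequality for $\omega_t$, and with it the iteration improves the error $o(T)$ to $(\log T)^4$. We then descend from the scale of the diameter to the scale of $U$. The errors made on the way grow less than linearly in the distance, precisely because $k<n$, so they can be summed using the gradient estimate for harmonic functions.

Section \ref{convex} studies $u$ near a vertex. Section \ref{prelim} contains the trace inequality and some auxiliary results. Theorem \ref{main} is proved in section \ref{limits}. Section \ref{examples} gives examples and section \ref{further} lists what remains open.

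\section{Some facts from convex geometry}\label{convex}
We first recall the transport problem of \cite{li2}. Let
$$\Pi=\Big\{\xi\in\R^{k+1}:\ \xi_i\geq0,\ \sum d_i\xi_i=1\Big\},$$
with vertices $b_i=e_i/d_i$. Put $\sigma(p)=1+\sum_{j=0}^kp_j$ and
$$\Gamma_i=\{p\in\R^{k+1}:\ p_i=0,\ p_j\leq0\text{ for all }j,\ \sigma(p)\geq0\},\qquad\Gamma=\bigcup\Gamma_i.$$
The cotangent space of $\Pi$ is $\R^{k+1}/\R(d_0,\dots,d_k)$. The projection identifies $\Gamma$ with a simplex in this space, on which
$$\sigma=\min_i\sigma_i,\qquad \sigma_i(p)=1+\sum_jp_j-d_*p_i/d_i.$$
Thus $\sigma$ is concave and vanishes on $\de\Gamma$, and $\sigma^mdp$ is a doubling measure. The following is a special case of results in \cite{br}, \cite[Theorem 1.1]{js} and \cite{ca}.

\begin{thm}[Brenier, Jhaveri-Savin, Caffarelli]\label{ot}
There is a convex function $u$ on $\Pi$, unique up to a constant, whose gradient pushes Lebesgue measure to a multiple of $\sigma^mdp$. The map $\nabla u:\Pi\to\Gamma$ is a H\"older homeomorphism with H\"older inverse. In the interior $u$ is $C^2$, and in the coordinates $y=(\xi_1,\dots,\xi_k)$ it satisfies
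\begin{equation}\label{rma}
\sigma(\nabla u)^m\det D^2u=c_0
\end{equation}
for a constant $c_0>0$.
\end{thm}

In particular $u$ and $u^*(p)=\max_\Pi(p\cdot\xi-u)$ are strictly convex on $\Pi$ and $\Gamma$. We normalize $u(b_0)=0$, and set $p^0=\nabla u(b_0)\in\Gamma$ and $u_1(y)=u(\xi)-p^0\cdot(\xi-b_0)$. Let $Q=[0,\infty)^k$.

\begin{prop}\label{vertex}
\begin{enumerate}
\item[(i)] $c|y|^\alpha\leq u_1\leq C|y|^\alpha$ and $|\nabla u_1|\leq C|y|^{\alpha-1}$.
\item[(ii)] Every limit $\Phi:Q\to\R$ of $u_T$ along a sequence $T\to\infty$ is homogeneous of degree $\alpha$.
\item[(iii)] $p^0_0=0$, $p^0_j<0$ for $j\geq1$, and $\sum p_j^0=-1$.
\item[(iv)] If $k\leq2$ then $\Phi$ is unique.
\end{enumerate}
\end{prop}

The proof uses a variant, involving only first derivatives, of the monotonicity formula of Collins-Tong \cite{ct}.

\begin{proof}
We use the coordinates $y$ and the dual coordinates $p\in\R^k$, translated so that $p^0=0$, and we write $u$ for $u_1$. The gradients of the $\sigma_i$ are $n_0=\one=(1,\dots,1)$ and $n_j=\one-(d_*/d_j)e_j$. The set $I=\{i:\sigma_i(0)=0\}$ is not empty, since $p^0\in\de\Gamma$.

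\emph{Monotonicity.} Regard $p=\nabla u(y)$ and $u^*=y\cdot p-u\geq0$ as functions of $y$. Let $\kappa=n/k$. For $s\geq1$ consider the probability measures
$$\pi=e^{-su}dy/N(s),\qquad\pi^*=e^{-\kappa su^*}dy/N^*(s)$$
on $\Pi$, with expectations $E$ and $E^*$. Integrate the divergence of $ye^{-su}$ over $\Pi$, and that of $p\,\sigma^me^{-\kappa su^*}$ over $\Gamma$. Since $p\cdot\nabla\sigma\leq\sigma$, we get
\begin{equation}\label{poh}
sE[u+u^*]\leq k,\qquad \kappa sE^*[u+u^*]\leq n.
\end{equation}
Put $a=sE[u]$ and $a^*=\kappa sE^*[u^*]$. The relative entropies $\mathcal H=E[\log(\pi/\pi^*)]$ and $\mathcal H^*=E^*[\log(\pi^*/\pi)]$ are nonnegative, and \eqref{poh} gives
$$\mathcal H\leq-a+\kappa(k-a)+\log\frac{N^*}N,\qquad \mathcal H^*\leq-a^*+\frac{n-a^*}\kappa-\log\frac{N^*}N.$$
Hence $\mathcal H$, $\mathcal H^*$ and $|\log(N^*/N)|$ are bounded, and $\mathcal M=sN^{1/k}(N^*)^{1/n}$ satisfies
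\begin{equation}\label{mono}
\frac{d\log\mathcal M}{d\log s}=1-\frac ak-\frac{a^*}n\geq\frac{\mathcal H+\mathcal H^*}{n+k}\geq0.
\end{equation}
In particular $\mathcal M\geq c$.

\emph{Proof of (i).} Let $K=\{u\leq1/s\}$, let $r$ be its diameter, and let $w=E^*[y]$. Since $\{u\leq j/s\}\subset jK$, both $N$ and $N^*$ are comparable to $|K|\geq cs^{-k}$. For the same reason, if $l$ is linear then the slab $|l-l(w)|\leq\ve\osc_Kl$ has $\pi$-measure at most $C\ve$. As $\mathcal H^*$ is bounded, its $\pi^*$-measure is at most $1/2$ for a small fixed $\ve$. Therefore
\begin{equation}\label{width}
\osc_Kl\leq CE^*|l-l(w)|=2CE^*(l-l(w))_+.
\end{equation}
Taking $l=\sum y_j\geq0$ gives $r\leq C|w|$.

Integration by parts on $\Gamma$ gives
\begin{equation}\label{bary}
\kappa sw=\sum_i\lambda_in_i,\qquad\lambda_i=mE^*[1_{\Gamma_i}/\sigma]\geq0.
\end{equation}
If $i\notin I$ then $u^*\geq c$ on $\Gamma_i$, so $\lambda_i=O(e^{-cs})$. If $i\in I$ then $n_i\cdot q\geq\sigma(q)$ for $q\in\Gamma$. Thus
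$$q\cdot w\geq c|w|\sigma(q)-O(e^{-cs})\quad\text{for all }q\in\Gamma.$$
Let $K^*=\{q\in\Gamma:u^*(q)\leq2k/s\}$. It has $\pi^*$-probability at least $1/2$, so $N^*\leq C\int_{K^*}\sigma^m$. For $q\in K^*$ we have $q\cdot y\leq u(y)+2k/s$, and $E^*[u]\leq k/s$. The last display and \eqref{width} then give
$$\sigma(q)\leq\frac C{sr},\qquad \osc_K(q\cdot y)\leq\frac Cs.$$
By John's lemma the second bound implies $|K^*|\leq Cs^{-k}/|K|$. Hence
$$N^*\leq Cs^{-n}r^{-m}/|K|.$$
Now $\mathcal M\geq c$ yields $|K|^{m/k}\geq cr^m$, so $K$ contains a ball of radius $cr$. The two inequalities just used become $r^k\leq C(sr)^{-n}$ and $sr^\alpha\geq c$. So $r^\alpha$ is comparable to $1/s$, which shows that $u\geq c|y|^\alpha$ and that $\mathcal M$ is bounded. Moreover $|q|\leq C/(sr)$ on $K^*$, that is $u^*(q)\geq c|q|^{\alpha/(\alpha-1)}$ on $\Gamma$. Since $y\cdot\nabla u\geq u^*(\nabla u)$, the remaining bounds follow.

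\emph{Proof of (ii).} By (i) the $u_T$ are locally precompact, and their gradients converge almost everywhere along a convergent sequence. The map $\nabla\Phi$ pushes Lebesgue measure on $Q$ to a fixed multiple of $(\sigma_I)_+^mdp$, where $\sigma_I=\min_{i\in I}n_i\cdot p$. By \eqref{mono}, the integral of $\mathcal H\,d\log s$ over $[T^\alpha,2T^\alpha]$ tends to $0$. By dominated convergence, the measures $\pi$ and $\pi^*$ associated with $\Phi$ coincide. So $\Phi=\kappa(y\cdot\nabla\Phi-\Phi)$, which is homogeneity.

\emph{Proof of (iii).} We must show that $I=\{0\}$. We work with $\Phi$ and $s=1$, so that $E=E^*$. By \eqref{bary}, $w\in Q\setminus\{0\}$ is a nonnegative combination of the $n_i$ with $i\in I$. Since $(d_1,\dots,d_k)\cdot n_j=-d_0$ for $j\geq1$, we must have $0\in I$. Let $J=I\setminus\{0\}$. Then
$$\sum_{j\in J}p_j\de_j\sigma_I=\sum_{j\in J}p_j-d_*\max\Big(0,\max_{j\in J}p_j/d_j\Big)\leq0.$$
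Integrating by parts against $\sum_Jy_j\de_{y_j}$ and $\sum_Jp_j\de_{p_j}$ gives
$$E\Big[\sum_Jy_jp_j\Big]=|J|,\qquad\kappa E\Big[\sum_Jy_jp_j\Big]\leq|J|.$$
As $\kappa>1$, $J$ is empty.

\emph{Proof of (iv).} The case $k=1$ is clear. For $k=2$ put $\sigma=p_1+p_2$ and $\tau=(p_1-p_2)/\sigma$, and write $\Phi^*=(\sigma g(\tau))^{(n+2)/2}$ on $\{\sigma>0\}$, with $g>0$. Since $Q$ is convex, $\det D^2\Phi^*$ is a fixed multiple of $\sigma^m$ in the Alexandrov sense \cite{ca}. This reads $g''=c'g^{-n-1}$ with $c'$ fixed. So $g=ag_0(b(\tau-\tau_0))$ with $a,b>0$ and $a^{n+2}b^2=c'$, where $g_0$ is the even solution of $g_0''=g_0^{-n-1}$ with $g_0(0)=1$. As $\tau\to\pm\infty$ we have $g_0'\to\pm l_1\neq0$ and $g_0-\tau g_0'\to l_0$ for some constants $l_0,l_1$. Hence
$$(g-\tau g',g')\to a(l_0\mp b\tau_0l_1,\pm bl_1).$$
These vectors span the edges of the image of $\nabla\Phi^*$. That image is $Q$, whose edges in these coordinates are spanned by $(1,\pm1)$. So $\tau_0=0$ and $b=l_0/l_1$, which determines $g$.
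\end{proof}

\section{Preliminary remarks}\label{prelim}
In this section we recall what is known about $\omega_t$ and prove the trace inequality. Constants are independent of $t$. For a K\"ahler form $\omega$ we write $\Delta f=\operatorname{tr}_\omega dd^cf$ and $|\de f|^2=\operatorname{tr}_\omega(df\wedge d^cf)$. Products of currents are understood in the sense of Bedford-Taylor \cite{bt}.

Write $\omega_t=\theta+dd^c\psi_t$. The analogues for our family of the diameter and $L^\infty$ bounds of \cite{to} are due to Li-Tosatti \cite{lt1} and Y. Li \cite{li1}:
\begin{equation}\label{known}
\operatorname{diam}(X_t,\omega_t)\leq CT^{1/2},\qquad\osc\psi_t\leq CT.
\end{equation}
We use the standard consequences of $\mathrm{Ric}\geq0$ (see \cite{pli}): volume and Laplacian comparison, the Cheng-Yau gradient estimate, the Li-Yau Harnack inequality for the heat equation, the bound $\lambda_1\geq c\operatorname{diam}^{-2}$, and the mean value inequality
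\begin{equation}\label{mvi}
f(z)\leq C+\frac C{\operatorname{Vol}B(z,1)}\int_{B(z,1)}f_+\qquad\text{if }\Delta f\geq-n\text{ on }B(z,1).
\end{equation}

Let $\mu_t$ be the volume form on $X_t$ given by the residue of $(F_0\cdots F_k-tF)^{-1}$, and let $\mu=\mu_0|_U$. Put $Y(S)=\{\rho<S\}\subset X_t$. We allow $t=0$, in which case $T=\infty$ and $Y(S)=\Omega_S$.

At a point of $D_0$, let $J$ be the set of $j\geq1$ such that $D_j$ contains the point. Choose rational functions $z_0,\dots,z_n$ which are coordinates on a neighborhood of a closed polydisc, with $D_j=\{z_j=0\}$ for $j\in J\cup\{0\}$. Then $X_t$ has equation $z_0\prod_Jz_j=tg(z)$. So where $\rho<T-C$ it is a graph over $(z_1,\dots,z_n)$. We call $\log z_j$ ($j\in J$) and $z_l$ ($l\notin J$, $l\geq1$) \emph{cylindrical coordinates}. In them, $z_0$ and its derivatives are $O(e^{(\rho-T)/2})$, the $x_j$ with $j\geq1$ are Lipschitz, and $\mu_t$ is comparable to Lebesgue measure. In particular $\mu(\Omega_R)$ is comparable to $R^k$ for large $R$. Also $\Omega_R$ is then smooth and connected, since $\rho$ has no large critical values on $U$.

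A \emph{coordinate curve} is obtained by fixing all but one of $z_1,\dots,z_n$. It is part of an algebraic curve of bounded degree. So its area for a K\"ahler form in $c_1(L)$ is uniformly bounded.

On the region where $x_1,\dots,x_k>A$ and $\rho<T-A$, the coordinates $z_0,\dots,z_k$ are $O(e^{-cA})$. Since $\theta|_Z$ is Ricci-flat, we can multiply all $\mu_t$ by one constant so that on this region
\begin{equation}\label{vol}
\Xi:=\frac{n!}{m!}\theta^m\wedge\prod_{j=1}^kdx_j\wedge d^cx_j=(1+O(e^{-cA}))c_0^{-1}\mu_t.
\end{equation}
As $\int_Z\theta^m=d_0\cdots d_kL^{n+1}$, we also have there
\begin{equation}\label{push}
x_*\Xi=(1+O(e^{-cA}))\frac{n!}{m!}d_0L^{n+1}dx.
\end{equation}
If $g$ is convex and $C^2$, and $a+\sum\de_jg\geq0$, then keeping one term of the binomial expansion gives
\begin{equation}\label{top}
(a\theta+dd^cg(x))^n\geq\Big(a+\sum\de_jg\Big)^m\det D^2g\ \Xi.
\end{equation}
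We will combine these with the identity
\begin{equation}\label{simplex}
\frac{n!}{m!}\int_Q\Big(a-\sum q_j\Big)_+^mdq=a^n.
\end{equation}
All of this applies with another index $i$ in place of $0$. The normalization of $\mu_t$ does not change, because the passage from $(d_j\xi_j)_{j\neq0}$ to $(d_j\xi_j)_{j\neq i}$ is unimodular.

The next lemma takes the place of the length estimate in \cite{dps,to}.

\begin{lem}\label{trace}
Let $t$ be small, let $S\leq\frac{k+1}{k+2}T$ be large, and put $S'=\frac{2k+3}{2k+2}S$. Let $\omega$ be a K\"ahler form on $Y(S')$ for which the coordinate curves have area at most $C\Lambda$. Then for $1\leq A\leq S$ and $f\in W^{1,2}$,
$$\int_{Y(S)\cap\{\min_{j\geq1}x_j\leq A\}}f^2d\mu_t\leq CA\,\mathcal E,$$
where
$$\mathcal E=\Lambda\int_{Y(S')}|\de f|^2d\mu_t+\frac1S\int_{Y(S')\setminus Y(S)}f^2d\mu_t.$$
\end{lem}

\begin{proof}
We may assume that $f$ is smooth. Let $\mathcal C\subset Y(S')$ be a disc or a cylinder in a coordinate curve, with its flat metric. By Cauchy-Schwarz,
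$$\Big(\int_{\mathcal C}|df|_{\rm flat}\Big)^2\leq C\Big(\int_{\mathcal C}\omega\Big)\int_{\mathcal C}|\de f|^2_\omega.$$
In real dimension two $W^{1,1}\subset L^2$. Hence
\begin{equation}\label{band}
\int_{\mathcal B}f^2\leq C\int_{\mathcal B'}f^2+C\Lambda\int_{\mathcal C}|\de f|^2_\omega
\end{equation}
whenever $\mathcal B,\mathcal B'$ are bands of unit length in a cylinder $\mathcal C$, of any length. The same holds when $\mathcal B=\mathcal C$ is the unit disc and $\mathcal B'$ is a fixed smaller disc.

Fix a constant $b$, a chart, and $j\in J$. A $z_j$-cylinder which meets $Y(S+b)$ contains at least $cS$ disjoint unit bands lying in $Y(S')\setminus Y(S)$. Average \eqref{band} over these choices of $\mathcal B'$ and integrate over the other coordinates. For every $l\geq0$ we get
\begin{equation}\label{slice}
\int_{Y(S+b)\cap\{l\leq-\log|z_j|\leq l+1\}}f^2d\mu_t\leq C_b\mathcal E.
\end{equation}
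Summing over $l\leq CA$ proves the lemma in the charts centered on $Z$.

Call a point of $D_0$ good if it has a neighborhood $V\subset M$ such that, for each $b$, $\int_{V\cap Y(S+b)}f^2d\mu_t\leq C_b\mathcal E$ for all data as in the statement. By compactness it suffices to show that all points of $D_0\setminus Z$ are good.

Let $D_J^\circ$ be the stratum of points with a given $J\neq\{1,\dots,k\}$. It is connected, because the $D_i$ are ample. Applying \eqref{slice} in a chart centered on $D^\circ_{J\cup\{j\}}$, with $j\notin J$, shows that $D_J^\circ$ contains good points. The good points form an open set. If the chart centered at a point of $D_J^\circ$ contains a good point of $D_J^\circ$, apply the disc version of \eqref{band} in each variable $z_l$, $l\notin J$, in turn. Since $\rho$ changes by a bounded amount on these discs, the center is good. So the good points are also closed in $D_J^\circ$.
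\end{proof}

\begin{lem}\label{embed}
For small $c_1>0$ there are holomorphic embeddings $\iota_t:\Omega_{2c_1T}\to X_t$ converging to the inclusion, with $x\circ\iota_t-x=O(e^{-cT})$ and $\iota_t^*\mu_t=(1+O(e^{-cT}))\mu$.
\end{lem}

\begin{proof}
The variety of pairs $(z,t)$ with $z\in X_t\setminus(D_1\cup\dots\cup D_k)$ is affine, and $t$ is a submersion along $U$. So it carries an algebraic vector field $V$ with $V(t)=1+tg$, for a regular function $g$. For $|t|\leq1$ every regular function is $O(e^{C\rho})$, and $e^\rho$ is polynomially bounded in affine coordinates. Hence for small $c_1$ the flow of $V/V(t)$ for complex time $t$ is defined on $\Omega_{2c_1T}$. It changes the coordinates, the functions $x_j$ and the logarithm of the relative volume form by $O(|t|e^{Cc_1T})$.
\end{proof}

\begin{lem}\label{aux}
Let $R$ be large, $E\subset\Omega_R$ compact, and $\ve>R^{-k}\mu(E)$. There is a smooth plurisubharmonic $w$ on $\Omega_R$ with $-CR^\alpha\ve^{1/2n}\leq w\leq0$, such that $\Delta w\geq2n$ on $E$ for every K\"ahler form with $\omega^n\leq2\mu$.
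\end{lem}

\begin{proof}
We use Ko\l odziej's estimate in the form of \cite[Theorem A]{dgg}. Let $\vartheta$ be a K\"ahler form and $\nu$ a probability measure on a compact $n$-fold, with $\int e^{-a(\zeta-\sup\zeta)}d\nu\leq C'$ for all $\vartheta$-psh $\zeta$. If $(\vartheta+dd^c\zeta)^n=(\int\vartheta^n)f\nu$ and $\int f^2d\nu\leq C'$, then $\osc\zeta$ is bounded in terms of $n,a,C'$.

On $D_0$ choose a smooth positive probability measure $\nu\leq Ce^{CR}\theta^n$ which is comparable to $R^{-k}\mu$ on $\Omega_R$. Take $\vartheta=\theta/R$. If $\zeta$ is $\vartheta$-psh with $\sup\zeta=0$, Skoda's inequality for $\theta$ gives $\nu\{\zeta<-s\}\leq Ce^{CR-cRs}$. So the hypothesis holds uniformly in $R$. Choose a smooth $f>0$ with $\int fd\nu=1$, $\int f^2d\nu\leq C$, and $f\geq c\ve^{-1/2}$ on $E$, and let $\zeta$ be the solution given by \cite{yau}. Up to an additive constant, $w=CR^{k/n}\ve^{1/2n}(x_1+R\zeta)$ has the required size and satisfies $(dd^cw)^n\geq2^{n+1}\mu$ on $E$. The arithmetic-geometric mean inequality finishes the proof.
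\end{proof}

\section{Limits of Ricci-flat metrics}\label{limits}
We now prove Theorem \ref{main}. We first compare $\psi_t$ with $u$ on all of $X_t$, and then improve the comparison one scale at a time near $D_0$.

At the scale $T$ we put $A=(\log T)^2$, and we call a quantity \emph{negligible} if it is $O(e^{-cA})$. A set or a measure is negligible if its mass is. Negligible quantities stay negligible when multiplied by powers of $T$. Let $\hat x=(x_0,\dots,x_k)$ and
$$\Psi^\flat=\max_{p\in\Gamma}\big(p\cdot\hat x-Tu^*(p)\big).$$
On $X_t$ we have $\sum d_ix_i=T+d_*x_F$. By Proposition \ref{vertex}(iii), $\nabla u\in\Gamma_0$ near $b_0$. So, for small $c_1$,
\begin{equation}\label{flat}
\Psi^\flat-p^0\cdot\hat x=Tu_1(x/T)\quad\text{on }Y(3c_1T).
\end{equation}

\begin{prop}\label{global}
After adding a constant to $\psi_t$, we have $\psi_t\geq\Psi^\flat-CA^2$ on $X_t$. The opposite bound $\psi_t\leq\Psi^\flat+CA^2$ holds outside a negligible set, and everywhere on $Y(2c_1T)$. The number $a_t$ defined by $(a_t\omega_t)^n=\mu_t$ equals $(1+O(A/T))T^{k/n}$.
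\end{prop}

\begin{proof}
\emph{Step 1: the model.} Let $\tilde T=T-d_*A$ and $\xi_i=(x_i-A)/\tilde T$, and put
$$\Psi=\tilde T\max_{p\in\Gamma}\big(p\cdot\xi-u^*(p)\big),\qquad\omega'=\theta+dd^c\Psi.$$
The function $\Psi$ is continuous and $\theta$-psh, with $|\Psi|\leq CT$ and $|\Psi-\Psi^\flat|\leq CA$. On $X_t\setminus\{F=0\}$ we have $\sum d_i\xi_i=1+\ve$, where $\ve=d_*x_F/\tilde T>0$. Let $\xi^{(i)}=\xi-\ve b_i$, which depends only on the $x_j$ with $j\neq i$.

Let $G_i$ be the open set where $\xi^{(i)}\in\Pi$ and $\nabla u(\xi^{(i)})$ is in the interior of $\Gamma_i$. Since $p\cdot\xi=p\cdot\xi^{(i)}+\ve p_i/d_i$, on $G_i$ the maximum is attained only at $p=\nabla u(\xi^{(i)})$. So the $G_i$ are disjoint, and $\Psi=\tilde Tu(\xi^{(i)})$ on $G_i$. By \eqref{rma} and \eqref{vol}--\eqref{simplex}, up to negligible relative errors,
$$\omega'^n\geq\tilde T^{-k}\mu_t\ \text{ on }G_i,\qquad\tilde T^{-k}\mu_t(G_i)=d_iL^{n+1}.$$
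These masses add up to the total mass $d_*L^{n+1}$ of $\omega'^n$. Hence, with $G=\bigcup G_i$,
\begin{equation}\label{mass}
\omega'^n=\tilde T^{-k}1_G\,\mu_t+\text{a negligible signed measure}.
\end{equation}

\emph{Step 2: the set $B=X_t\setminus G$ is thin.} We claim that for $0\leq f\leq1$,
\begin{equation}\label{thin}
\int_Bf^2d\mu_t\leq CA\int_{X_t}\Big(|\de f|^2_{\omega_t}+\frac{f^2}T\Big)d\mu_t+O(e^{-cA}).
\end{equation}
Near $\{F=0\}$ there are coordinates in which $F=w$ and $X_t$ is $\{\prod z_j=tw\}$. For fixed $w$ the mass of $\mu_t$ is at most $C(T+|\log|w||)^k$. So $\{x_F>A\}$ is negligible. Its complement is covered by $Y(\frac{k+1}{k+2}T)$ and the analogous sets for the other components. Hence Lemma \ref{trace}, with $\Lambda=1$, proves \eqref{thin} for the set $\{\min_ix_i\leq CA\}$ in place of $B$. For the set $\{\min_ix_i\leq C\}$ it gives the same bound without the factor $A$.

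It remains to consider the points of $B$ where $x_F\leq A$ and all $x_i\geq(d_*+2)A$. There all the $\xi^{(i)}$ lie in $\Pi$, at distance at least $1/T$ from its boundary. Choose $i$ minimizing $u(\xi^{(i)})$, and let $p=\nabla u(\xi^{(i)})$. As the point is not in $G_i$, we have $p_j=0$ for some $j\neq i$, so $p\cdot(b_j-b_i)\geq0$. On the other hand $u$ is no smaller at $\xi^{(j)}=\xi^{(i)}-\ve(b_j-b_i)$. So the minimum of $u$ on the line through these two points is attained at a point $\eta$ between them. Let $B_{ij}$ be the set of points for which this holds with given $i,j$.

Use charts for the component $D_i$ centered on $Z$, and take two points of $B_{ij}$ on one $z_j$-cylinder. Their coordinates $x_l$, $l\neq i,j$, differ negligibly, because $z_i$ and $z_j$ are negligible. Let $\eta,\eta'$ be the corresponding minima and $q=\nabla u(\eta)-\nabla u(\eta')$. Since $q\cdot(b_j-b_i)=0$, the product $q\cdot(\eta-\eta')$ is negligible. If $\gamma$ is the H\"older exponent of $\nabla u$, convexity gives
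$$q\cdot e\leq q\cdot(\eta-\eta')+C|e|^{1+\gamma}\quad\text{whenever }\eta'+e\in\Pi.$$
So $q$ is negligible, and by Theorem \ref{ot} so is $\eta-\eta'$. Therefore $B_{ij}$ meets each $z_j$-cylinder in at most $CA$ unit bands.

Apply \eqref{band} to these bands, taking for $\mathcal B'$ the outermost band, where $x_j\leq C$. The cylinder between them stays in the graph region $\sum_{l\neq i}d_lx_l<T-A$. Integrating over the other coordinates and using the bound on $\{\min_ix_i\leq C\}$ proves \eqref{thin}.

Taking $f=1$ gives $\mu_t(B)\leq C(A/T)\mu_t(X_t)$. With \eqref{mass}, this proves the statement about $a_t$. It also shows that
\begin{equation}\label{defect}
\tilde T^k|\omega'^n-\omega_t^n|\leq C\nu+\text{a negligible measure},\qquad\nu=(1_B+A/T)\mu_t.
\end{equation}

\emph{Step 3: the iteration.} Normalize $\psi_t$ so that $\Psi-\psi_t$ has median zero for $\mu_t$, and let $v=\pm(\Psi-\psi_t)$. For $s\geq0$ and $\ell\geq1$ let $f=\chi(v)$, where $\chi$ increases smoothly from $0$ to $1$ on $[s,s+\ell]$, with $\chi'\leq2/\ell$. As in \cite{to}, the current $\Theta=\sum_{j=0}^{n-1}\omega'^j\wedge\omega_t^{n-1-j}$ dominates $\omega_t^{n-1}$, and so
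$$\int df\wedge d^cf\wedge\omega_t^{n-1}\leq\frac2\ell\int df\wedge d^cv\wedge\Theta\leq\frac2\ell\int f\,|\omega'^n-\omega_t^n|.$$
Since $f$ vanishes on half of the volume, \eqref{known} and the Poincar\'e inequality give $\int f^2d\mu_t\leq CT\int|\de f|^2d\mu_t$. Using \eqref{thin} and \eqref{defect} we obtain
\begin{equation}\label{iterate}
\nu\{v>s+\ell\}\leq\frac{CA}\ell\,\nu\{v>s\}+O(e^{-cA}).
\end{equation}
Take $\ell=2CA$ and iterate $\lceil A\rceil$ times. We find that $\{v>CA^2\}$ is negligible.

Now $|v|\leq CT$ and $\Delta(\Psi-\psi_t)\geq-n$. By \eqref{known} and volume comparison, unit balls of $\omega_t$ have volume at least $cT^{-n}$. So \eqref{mvi} gives $\Psi-\psi_t\leq CA^2$ everywhere. By \eqref{flat}, $\Psi^\flat$ is uniformly Lipschitz in cylindrical coordinates on $Y(3c_1T)$. The submean inequality for the $\theta$-psh function $\psi_t$, on polydiscs of fixed radius in these coordinates, gives the opposite bound on $Y(2c_1T)$.
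\end{proof}

Put $\phi=\psi_t-p^0\cdot\hat x$. By Proposition \ref{vertex}(iii), $-p^0\cdot\hat x$ is comparable to $\rho$, and $dd^c\phi\leq\omega_t$ on $X_t$ with equality where $\rho<\infty$. Define
$$\varphi_t=a_t\big(\phi\circ\iota_t-\phi(\iota_t(z_*))\big).$$
Proposition \ref{global}, Lemma \ref{embed} and \eqref{flat} give, on $\Omega_{3c_1T/2}$,
\begin{equation}\label{start}
(dd^c\varphi_t)^n=(1+O(e^{-cT}))\mu,\qquad|\varphi_t-u_T(x)|\leq CT^{k/n}(\log T)^4.
\end{equation}

\begin{lem}\label{grad}
If $c_1$ is small, there are $c_2,C_0>0$ such that, for the metric $dd^c\varphi_t$,
$$|\de\varphi_t|^2\leq C_0\big(\varphi_t-\inf\nolimits_{\Omega_{3c_1T/2}}\varphi_t\big)\quad\text{on }\Omega_{c_2T}.$$
\end{lem}

\begin{proof}
The statement is scale invariant, so we use $\omega_t$. In the definition of $\Psi^\flat$ take $p=p^0+\tau(0,1,\dots,1)$ with $\tau\geq0$ small. By Proposition \ref{vertex}(i), $u^*(p)\leq C\tau^{\alpha/(\alpha-1)}$. Optimizing in $\tau$ and using Proposition \ref{global} we get, on all of $X_t$,
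$$\phi\geq cT\min(1,\rho/T)^\alpha-CA^2,\qquad-\psi_t\leq C\min(T,\rho)+CA^2.$$
On $Y(2c_1T)$ we also have $\phi\leq CT(\rho/T)^\alpha+CA^2$. For small $c_1$ it follows that $-\psi_t\geq c\rho-CA^2$ there.

Let $z\in Y(2c_2T)$, $s=c_2^\alpha T$ and $z'\in B(z,\sqrt s)$. Since $\Delta\phi\leq n$, we have $e^{2s\Delta}\phi(z)\leq Cs$. By Jensen's inequality, $e^{2s\Delta}\min(T,\rho)(z)\leq Cc_2T$. Since $\Delta\psi_t\leq n$, the Li-Yau Harnack inequality gives
$$-\psi_t(z')\leq e^{s\Delta}(-\psi_t)(z')+ns\leq Cc_2T.$$
For small $c_2$ the ball $B(z,\sqrt s)$ therefore misses $\{\rho=c_1T\}$, so it lies in $Y(c_1T)$, where $\Delta\phi=n$.

Let $\phi_0$ be the infimum of $\phi$ on this ball, and $r=c(\phi(z)-\phi_0)^{1/2}\leq\sqrt s$. If $r=0$ then $\de\phi(z)=0$. Otherwise, for a suitable constant $C_n$, the function $\phi-\phi_0+C_n(r^2-\tau^2)$ is positive and harmonic on $B(z,r)\times(-r,r)$. The Cheng-Yau estimate gives $|\de\phi|(z)\leq Cr$.
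\end{proof}

The next proposition is an improvement of flatness in the spirit of Savin \cite{sa}. Here the model is singular, and the linear theory is supplied by the unknown metric. We may decrease $c_2$.

\begin{prop}\label{decay}
There are $\lambda\in(0,1)$ and $R_0$ with the following property. Suppose that $R_0\leq R\leq c_2T$ and that on $\Omega_R$
$$|\varphi_t-u_T(x)|\leq R^\beta,\qquad|\de\varphi_t|^2\leq C_0(\varphi_t+R^\beta).$$
Then $|\varphi_t-u_T(x)|\leq(\lambda R)^\beta$ on $\Omega_{\lambda R}$.
\end{prop}

\begin{proof}
Write $\varphi=\varphi_t$, $\omega=dd^c\varphi$, $\delta=R^\beta$ and $r=\lambda R$. Now $A=(\log R)^2$, and ``negligible'' refers to this $A$. Constants do not depend on $\lambda$, and $o(\cdot)$ refers to $R\to\infty$ with $\lambda$ fixed. Note that $A^2R^{\alpha-1}=o(\delta)$ and $\delta=o(R^\alpha)$.

\emph{Step 1: a diameter bound.} The function $(\varphi+R^\beta)^{1/2}$ is uniformly Lipschitz, and $\varphi$ is comparable to $\rho^\alpha$ up to $o(R^\alpha)$. So there is a constant $C_1$ such that $B(z,s^{\alpha/2})\Subset\Omega_{C_1s}$ whenever $r\leq s\leq R/C_1$ and $z\in\Omega_s$.

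Let $\tau\leq s^{\alpha/2}$, and apply Lemma \ref{aux} to $\overline{B(z,\tau)}\subset\Omega_{C_1s}$. By Laplacian comparison $w-c\operatorname{dist}(z,\cdot)^2$ is subharmonic on this ball. So $c\tau^2\leq\osc w$, that is
\begin{equation}\label{balls}
\mu(B(z,\tau))\geq cs^k(\tau^2/s^\alpha)^{2n}.
\end{equation}
Hence the connected set $\Omega_s$ is covered by a bounded number of balls $B(z,s^{\alpha/2})$. Any two of its points are joined in $\Omega_{C_1s}$ by a path of length at most $Cs^{\alpha/2}$.

Let $\Lambda=CR^{\alpha-1}$ with $C$ large. The function $\max(\varphi,\Lambda(\rho-3R/4))$ equals $\varphi$ on $\Omega_{R/2}$, and equals its second argument near $\de\Omega_R$. So $\omega|_{\Omega_{R/2}}$ extends to a positive current on $D_0$ with bounded potentials, in the class $(d_*-d_0)\Lambda[\theta]$. In particular Lemma \ref{trace} applies to $\omega$ on $\Omega_{R/2}$, with this $\Lambda$.

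\emph{Step 2: the model.} Let $P=\{p\in\R^k:\sum p_j\geq0,\ p_j\leq\Lambda\}$. For small $c_2$ it lies in $T^{\alpha-1}(\Gamma_0-p^0)$, and it contains $\nabla u_T(y)$ for $\sum d_jy_j\leq R$. Let $u_T^*$ be the Legendre transform of $u_T$, and put
$$\Psi_R=\max_{p\in P}\big(p\cdot(x-A\one)-u_T^*(p)\big),\qquad\omega'=dd^c\Psi_R.$$
Then $\Psi_R$ is plurisubharmonic on $U$, and
\begin{equation}\label{size}
\Psi_R\leq\min(u_T(x),C\Lambda\rho)\ \text{ on }\Omega_{c_2T},\qquad\Psi_R\geq u_T(x)-CA\Lambda\ \text{ on }\Omega_R.
\end{equation}
The function $\Psi_R-\Lambda\sum x_j$ is bounded and $k\Lambda\theta$-psh on $D_0$. So $\omega'^n$ has total mass $(k\Lambda)^nd_0L^{n+1}$.

Let $G$ be the set where $\nabla u_T(x-A\one)$ is defined and lies in the interior of $P$. By \eqref{rma} and \eqref{vol}--\eqref{simplex}, $\omega'^n\geq(1-O(e^{-cA}))\mu$ on $G$, and $\mu(G)$ equals the total mass up to a negligible error. Moreover $\Omega_R\setminus G$ is the set $B=\{\min x_j\leq A\}\cap\Omega_R$, of measure at most $CAR^{k-1}$. Thus on $\Omega_R$, with $v=\Psi_R-\varphi$,
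\begin{equation}\label{local}
\begin{gathered}
|v|\leq2\delta,\qquad\Delta v\geq-n1_B-O(e^{-cA}),\\
\omega'^n=(1-1_B)\omega^n+\text{a negligible signed measure}.
\end{gathered}
\end{equation}

\emph{Step 3: $v$ is almost harmonic.} Choose cutoffs $\chi_1,\chi_2$ supported in $\Omega_{R/2}$, which are fixed smooth functions of $\varphi/R^\alpha$. We require $\chi_1=1$ on the support of $\chi_2$, and $\chi_2=1$ on $\Omega'=\Omega_{c_3R}$ for some $c_3\in(0,1/4)$. The gradient bound gives $\pm dd^c\chi_i\leq CR^{-\alpha}\omega$. Let
$$\Theta=\sum_{j=0}^{n-1}\omega'^j\wedge\omega^{n-1-j},\qquad\Theta'=\sum_{j=0}^{n-2}(n-1-j)\,\omega'^j\wedge\omega^{n-2-j}.$$
Then $dd^cv\wedge\Theta=\omega'^n-\omega^n$, $dd^cv\wedge\Theta'=\Theta-n\omega^{n-1}$ and $\omega\wedge\Theta'\leq n\Theta$. By cohomology, $\int_{\Omega_{R/2}}\omega\wedge\Theta\leq C\Lambda^n\leq CR^k$. Integrating by parts,
$$\int\chi_1dv\wedge d^cv\wedge\Theta=\frac12\int v^2dd^c\chi_1\wedge\Theta-\int\chi_1v(\omega'^n-\omega^n)\leq C\delta^2R^{k-\alpha},$$
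and therefore
\begin{align*}
n\int\chi_2\,dd^cv\wedge\omega^{n-1}&=\int\chi_2(\omega'^n-\omega^n)+\int dv\wedge d^cv\wedge dd^c\chi_2\wedge\Theta'\\
&\leq CAR^{k-1}+C\delta^2R^{k-2\alpha}=o(\delta R^{k-\alpha}).
\end{align*}
By the lower bound for $\Delta v$ in \eqref{local}, the measure $|\Delta v|\omega^n$ has mass $o(\delta R^{k-\alpha})$ on $\Omega'$.

Let $H$ be the harmonic function on $\Omega'$ with boundary values $v$. The solution of $\Delta g=-1$ with zero boundary values satisfies $0\leq g\leq CR^\alpha$, because $g+\varphi/n$ is harmonic. So Green's formula gives
\begin{equation}\label{L1}
\int_{\Omega'}|H-v|\,\omega^n\leq\int_{\Omega'}g\,|\Delta v|\,\omega^n=o(\delta R^k).
\end{equation}

By \eqref{size} at the scale $2r$ and Proposition \ref{vertex}(i), there is a constant $C_2>2$ such that $\Psi_{2r}\leq u_T(x)-r^\alpha$ on $\de\Omega_{C_2r}$. We assume $C_1^2C_2\lambda\leq c_3$. By Step 1 and the Cheng-Yau estimate, $|\de H|\leq C\delta R^{-\alpha/2}$ on $\Omega_{c_3R/C_1}$. The diameter bound then gives
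\begin{equation}\label{oscH}
\osc_{\Omega_{C_2r}}H\leq C\lambda^{\alpha/2}\delta.
\end{equation}

\emph{Step 4: the upper bound.} Let $f=\chi(v-H)$, with $\chi$ as in the proof of Proposition \ref{global} and $s>0$. It has compact support in $\Omega'$. Let $\nu=(1_B+A/R)\mu$. Testing the lower bound for $\Delta v$ against $f$ gives
$$\int|\de f|^2d\mu\leq\frac C\ell\,\nu\{v-H>s\}+O(e^{-cA}).$$
Lemma \ref{trace} with $S=c_3R$, used once with $A$ and once with $S$ in place of $A$, gives $\int f^2d\nu\leq CA\Lambda\int|\de f|^2d\mu$. So \eqref{iterate} holds for $v-H$, with $CA\Lambda$ in place of $CA$. Hence $v-H\leq CA^2\Lambda$ outside a negligible set. By \eqref{mvi} and \eqref{balls},
\begin{equation}\label{upper}
v\leq H+o(\delta)\quad\text{on }\Omega_r.
\end{equation}

\emph{Step 5: the lower bound.} Let $h=\inf_{\Omega_{C_2r}}H$ and fix $\ve>0$. By \eqref{L1} the set $E=\{v\leq h-\ve\delta\}\cap\overline{\Omega}_{C_2r}$ has measure $o(R^k)$. Lemma \ref{aux} gives a plurisubharmonic $w\leq0$ of size $o(R^\alpha)$ with $\Delta w\geq2n$ on $E$. Put
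$$\kappa=8\delta/r^\alpha=o(1),\qquad\varphi^\sharp=(1-\kappa)\varphi+\kappa(\Psi_{2r}+w).$$
By \eqref{size} and the choice of $C_2$, the difference $\varphi^\sharp-\varphi$ is at most $o(\delta)$ on $\Omega_{C_2r}$, at most $-7\delta$ on its boundary, and at least $-o(\delta)$ on $\Omega_{2r}$. So the open set
$$O=\{\Psi_R-\varphi^\sharp<h-2\ve\delta\}\cap\Omega_{C_2r}$$
is relatively compact in $\Omega_{C_2r}$ and is contained in $E$. On $O$,
$$(dd^c\varphi^\sharp)^n\geq\big((1-\kappa)^n+2n\kappa(1-\kappa)^{n-1}\big)\omega^n\geq(1+\kappa)\omega^n.$$
The comparison principle \cite{bt} and \eqref{local} give
$$(1+\kappa)\int_O\omega^n\leq\int_O\omega'^n\leq\int_O\omega^n+O(e^{-cA}).$$
So $O$ is negligible, and $\varphi\leq\Psi_R-h+3\ve\delta$ on $\Omega_{2r}\setminus O$. In cylindrical coordinates $\Psi_R$ is $C\Lambda$-Lipschitz. The submean inequality for $\varphi$ therefore gives $v\geq h-4\ve\delta$ on all of $\Omega_r$.

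Since $\ve$ is arbitrary, this combines with \eqref{oscH} and \eqref{upper} to give
\begin{equation}\label{contract}
\osc_{\Omega_r}v\leq(C\lambda^{\alpha/2}+o(1))\delta.
\end{equation}
Finally $\varphi(z_*)=0$, $u_T(x(z_*))\leq C$, and $\Psi_R-u_T(x)=o(\delta)$ on $\Omega_R$. As $\beta<\alpha/2$, we can fix $\lambda$ with $C\lambda^{\alpha/2}\leq\lambda^\beta/4$, and then take $R_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R_j=\lambda^jc_2T$. We claim that $|\varphi_t-u_T(x)|\leq R_j^\beta$ on $\Omega_{R_j}$ as long as $R_j\geq R_0$. For $j=0$ this follows from \eqref{start}, since $\beta>k/n$. Suppose it holds up to the index $j$. As $u_T(x)\geq c\rho^\alpha$, after enlarging $R_0$ once and for all we have $\varphi_t>0$ on $\Omega_{3c_1T/2}\setminus\Omega_{R_j}$. Hence $\inf\varphi_t\geq-R_j^\beta$. By Lemma \ref{grad}, Proposition \ref{decay} applies with $R=R_j$, and the claim follows.

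Therefore on $\Omega_{c_2T}$
\begin{equation}\label{final}
|\varphi_t-u_T(x)|\leq C\rho^\beta,\qquad|\de\varphi_t|^2\leq C_0(\varphi_t+C).
\end{equation}
By \eqref{final} and Step 1 above, for $C\leq r\leq cT^{\alpha/2}$ the ball of radius $r$ about $z_*$ lies between $\Omega_{cr^{2/\alpha}}$ and $\Omega_{Cr^{2/\alpha}}$. So its volume is comparable to $r^{2k/\alpha}=r^{2nk/(n+k)}$. Volume comparison extends this to $1\leq r\leq T^{\alpha/2}$. This proves (a).

Embed $U$ in an affine space. By \eqref{final}, the unit balls centered in a given compact set lie in a fixed compact set. The Cheng-Yau estimate for the affine coordinates then bounds $dd^c\varphi_t$ from below on compact sets, and the equation in \eqref{start} bounds it from above. The Evans-Krylov and Schauder estimates show that the $\varphi_t$ are precompact in $C^\infty_{\rm loc}(U)$.

Suppose that $u_T\to\Phi$, as in Proposition \ref{vertex}. Any limit $\varphi$ of $\varphi_t$ along this sequence satisfies $(dd^c\varphi)^n=\mu$ and $\varphi=\Phi(x)+O(\rho^\beta)$. The function $(\varphi+C)^{1/2}$ is proper and Lipschitz, so $dd^c\varphi$ is complete.

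Let $\varphi'$ be another solution as in (b), with $\varphi'(z_*)=\varphi(z_*)$. Repeat the proof of Proposition \ref{decay} for $\omega=dd^c\varphi$, with $\Phi$ in place of $u_T$. This time take $\omega'=dd^c\varphi'$, $v=\varphi'-\varphi$ and
$$\delta=\delta(R)=\sup_{\Omega_R}|v|\leq CR^\beta.$$
The form $\omega'|_{\Omega_{R/2}}$ extends to $D_0$ as in Step 1. Now $\omega'^n=\omega^n$ and $\Delta v\geq0$ hold exactly, so all the errors coming from \eqref{local} disappear. Step 4 reduces to $v\leq H$. In Step 5, with $\varphi'$ in place of $\Psi_R$, the open set $O$ has measure zero and is empty. No lower bound for $\delta$ is needed, and \eqref{contract} gives $\delta(\lambda R)\leq\frac12\lambda^\beta\delta(R)$ for all large $R$. Iterating,
$$\delta(R)\leq2^{-j}\lambda^{j\beta}\delta(\lambda^{-j}R)\leq2^{-j}CR^\beta$$
for every $j$, so $\varphi'=\varphi$. In particular $\varphi_t$ converges along every sequence on which $u_T$ does. This proves (b), and (c) follows from Proposition \ref{vertex}(iv).
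\end{proof}

\section{Examples}\label{examples}
The basic examples have $M=\mathbb P^{n+1}$. Any partition of $n+2$ into at least $2$ and at most $n$ parts is allowed, with general polynomials $F_i$ and $F$.

For $n=2$ a quartic $K3$ surface can break into two quadrics. Then $T^{1/2}\omega_t$ converges on the complement of an elliptic curve in each quadric, and the limit has volume growth $r^{4/3}$, in agreement with \cite{hsvz,sz}.

The first new cases are quintic threefolds breaking into pieces of degrees $(1,2,2)$ or $(1,1,3)$. Here $Z$ is an elliptic curve. The whole family $T^{2/3}\omega_t$ converges on each of the three open components, for instance on the complement of two quadrics in $\mathbb P^3$. Balls about the base point have volume comparable to $r^{12/5}$ for $1\leq r\leq T^{5/6}$. This is the growth rate found in \cite{cl}.

A sextic fourfold can break into four pieces of degrees $(1,1,1,3)$. Then $T^{3/4}\omega_t$ subconverges on each open component, and every limit is complete with volume growth $r^{24/7}$.

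\section{Further directions}\label{further}
For $k\geq3$, Theorem \ref{main} shows that the rescaled metrics converge as soon as $u$ has a unique blow-up at the vertex. This is a question about the real Monge-Amp\`ere equation alone. It would follow from uniqueness of the homogeneous solutions studied in \cite{cty,cft}, which is part of the Liouville conjecture in \cite{cty}.

The assumption $k<n$ is used both in Proposition \ref{vertex} and in the choice of $\beta$. When $k=n$ the error coming from the divisors grows linearly in the distance, and the argument no longer closes.

Finally, we have not described the metric over the walls $(\nabla u)^{-1}(\Gamma_i\cap\Gamma_j)$, where Collins and Li expect a generalization of the Ooguri-Vafa type region of \cite{sz}. Proposition \ref{global} estimates the potential there, but it does not resolve the geometry near $\{F=0\}$.

\end{document}
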